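\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\sL}{\mathsf L}
\newcommand{\sE}{\mathsf E}
\newcommand{\sh}{\mathsf h}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\im}{Im}

\title{\bf Singular KAM Theory on Large Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

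\begin{abstract}\noindent
We study how much of the phase space of $N$ weakly coupled rotors is covered by invariant tori when $N$ is large. In 2011, Mulansky, Ahnert, Pikovsky and Shepelyansky found numerically that the measure of chaos in lattices of oscillators with coupling $\e$ is proportional to $N\e$. Regular motion should therefore prevail as long as $\e\ll1/N$.

For rotors on subsets of $\Z^d$ with a generic analytic pair potential, the cosine included, we prove this prediction up to an arbitrarily small loss in the exponent. The Gibbs probability of lying on a maximal KAM torus is at least $\exp(-N\e^{1-\delta})$, for every $N$ and every $\e\le\e_0(\delta)$. We also show that primary tori have probability at most $\exp(-cN\sqrt\e)$. Thus, for $N^{-2}\ll\e\le N^{-1-\delta}$, nearly all of phase space is filled by secondary tori.

The proof carries the singular KAM theory of Biasco and Chierchia over to systems with an unbounded number of simultaneous resonances.
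\end{abstract}

\section*{Introduction}

When the number $N$ of degrees of freedom is fixed, KAM theory \cite{A,AKN} shows that a small perturbation of a non-degenerate integrable system leaves most of phase space covered by invariant tori. In statistical mechanics $N$ is very large, and everything depends on how ``small'' scales with $N$. The standard test case is a lattice of rotors,
\[
H(p,q)=\sum_{x}\frac{p_x^2}2+\e\sum_{\langle x,y\rangle}V(q_x-q_y),\qquad (p,q)\in\R^N\times\T^N,
\]
with $V=-\cos$ as the main example. In 1984 Wayne \cite{W} proved that, in chains with short range interactions, tori persist for $\e$ below an inverse power of $N$. Earlier theorems required an inverse power of $N!$. Related results, and full dimensional tori in infinite systems, are found in \cite{FSW,P} and more recently in \cite{DFP,CDZZ}. To our knowledge, all these works deal with \emph{primary} tori, that is, with deformations of the unperturbed ones.

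This leaves open the following question. \emph{Up to which coupling is most of the phase space of $N$ rotors filled by invariant tori?}

The physics literature has a precise answer. Basko \cite{B} and Pikovsky and Fishman \cite{PF} argued that chaos in a weakly coupled chain is born at rare spots, so that the probability of regular motion has the form $e^{-wN}$. Mulansky, Ahnert, Pikovsky and Shepelyansky \cite{MAPS} measured the probability of a positive Lyapunov exponent in several lattices of nonlinear oscillators. One of them is the discrete time version of the rotor chain. They found
\[
P_{\rm chaos}\sim N\e ,
\]
and explained this law by resonances among three neighbouring oscillators.

In this paper we prove, for rotor lattices, the upper bound $P_{\rm chaos}\le N\e^{1-\delta}$ for every $\delta>0$. It follows from a bound $w\le\e^{1-\delta}$ that holds for all $N$. We do not prove the opposite inequality, which asserts the existence of chaos. We also show that the upper bound is out of reach of any theory of primary tori, because their probability tends to zero as soon as $\e\gg N^{-2}$.

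\medskip
The main idea comes from the singular KAM theory of Biasco and Chierchia \cite{BC2}. For fixed $N$ and generic potentials, they showed that the non-torus set has measure $O(\e|\log\e|^{11N+4})$, nearly as conjectured in \cite{AKN}. They do not discard simple resonances. They integrate them, and use the resulting action-angle variables very close to the separatrices. The logarithmic singularity at a separatrix forces the twist to be non-degenerate. Only double resonances are given up. For secondary tori at a single resonance, see also \cite{MNT}.

We now describe how this idea works on a lattice. A bond $\langle x,y\rangle$ is resonant when $|p_x-p_y|\lesssim\sqrt\e$, so a typical point has about $N\sqrt\e$ resonant bonds. For $\e\gg N^{-2}$, a typical point therefore lies in the multiply resonant set which is discarded in \cite{BC2}. However, the resonant bonds are far apart, and each of them is a system with one degree of freedom. We integrate all of them at once. We give up only those double resonances whose two components are close \emph{in the lattice}, and these have probability about $\e$ per site. The locality of resonances in rotor chains was used, for other purposes, in \cite{DH}.

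Three problems arise. First, no single scale of small divisors suits the whole lattice. We use analyticity radii that depend on the site and vary slowly (\S\ref{sec:structure}).

Second, the twist of a resonant bond blows up at separatrices and in general vanishes somewhere between them. Following \cite{BC2}, we deduce from the singularity that it vanishes only to finite order. This gives a non-degeneracy condition of R\"ussmann's type \cite{Ru}, uniformly in $N$ (\S\ref{sec:twist}).

Third, the number of Fourier modes of a given range grows at least exponentially with the range, which is too fast for the usual Diophantine conditions. We measure Fourier series in $\ell^s$ with a small $s>0$. We keep the resonant modes in the perturbation, and show that they are small for most choices of the actions (\S\ref{sec:kam}). This device is inspired by the fractional moments of Aizenman and Molchanov \cite{AM}. Lower bounds that are exponentially small in the volume appear, for disordered quantum chains, in \cite{DGHP}.

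\section{Results, Remarks, and Open Problems}

We begin with the definitions.

\smallskip\noindent
$\bullet$ \emph{The lattice.} $\Lambda\subset\Z^d$ is a finite connected set with $N\ge2$ sites. A \emph{bond} is a pair $b=(x,y)$ of sites such that $y-x$ belongs to the standard basis. We identify $b$ with the vector $\mathbf 1_x-\mathbf 1_y\in\Z^\Lambda$, and put $p_b=p_x-p_y$, $q_b=q_x-q_y$. Two distinct bonds are \emph{adjacent} if they share a site. Distances in $\Z^d$ and lengths $|k|$ of integer vectors are taken in the $\ell^1$ norm.

\smallskip\noindent
$\bullet$ \emph{The potential.} $V$ is a real analytic function on $\T=\R/2\pi\Z$ with zero mean. We assume that its critical points are non-degenerate, and that
\begin{equation}\label{generic}
3V''V''''\ne5(V''')^2\quad\text{at every local minimum.}
\end{equation}
These conditions are open and dense, and $V=-\cos$ satisfies them. The Hamiltonian is
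\begin{equation}\label{ham}
H(p,q)=\sum_{x\in\Lambda}\frac{p_x^2}2+\e\sum_bV(q_b),\qquad(p,q)\in\R^\Lambda\times\T^\Lambda .
\end{equation}

\noindent
$\bullet$ \emph{The measure.} $\PP$ is the Gibbs probability, proportional to $e^{-H}dp\,dq$. For $\e=0$ it is a product measure, denoted by $\PP_0$. Clearly
\begin{equation}\label{density}
e^{-CN\e}\le d\PP/d\PP_0\le e^{CN\e}.
\end{equation}
Throughout, $c$ and $C$ are positive constants independent of $\Lambda$ and $\e$.

\smallskip\noindent
$\bullet$ \emph{Tori.} A \emph{maximal KAM torus} is the image of a real analytic Lagrangian embedding of $\T^\Lambda$ that carries a Diophantine linear flow to the Hamiltonian flow. It is \emph{primary} if it is the graph of a $C^1$ map $q\mapsto p$, and \emph{secondary} otherwise.

\subsubsection*{Main Results}

\begin{theorem}\label{main}
For every $\delta>0$ there is $\e_0=\e_0(d,V,\delta)>0$ with the following property. For every $\Lambda$ and every $0<\e\le\e_0$, there is a compact union $\cT$ of maximal KAM tori of \eqref{ham} such that
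\[
\PP(\cT)\ge\exp(-N\e^{1-\delta}).
\]
\end{theorem}

\begin{theorem}\label{primary}
There are $c,\e_1>0$, depending only on $d$ and $V$, such that for every $\Lambda$ and $0<\e\le\e_1$ all invariant Lagrangian $C^1$ graphs of \eqref{ham} lie in a set of probability at most $\exp(-cN\sqrt\e)$.
\end{theorem}

Along a maximal KAM torus the linearized flow grows at most linearly. Hence we obtain the upper bound in the law of \cite{MAPS}.

\begin{corollary}
For $\e\le\e_0$ and every $\Lambda$, the probability that some Lyapunov exponent is non-zero is at most $N\e^{1-\delta}$.
\end{corollary}

The two theorems together give a second corollary.

\begin{corollary}
Let $N\to\infty$ with $N^2\e\to\infty$ and $\e\le N^{-1-\delta}$ for some $\delta>0$. Then the probability of lying on a secondary maximal KAM torus tends to $1$, and that of lying on a primary one tends to $0$.
\end{corollary}

\subsection*{Remarks and Open Problems}

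(R$_1$) Theorem \ref{main} imposes no relation between $N$ and $\e$. By scaling, both theorems hold at any temperature, with $\e$ replaced by the ratio of coupling to temperature.

\smallskip\noindent
(R$_2$) Theorem \ref{main} does not follow from \cite{BC2} even for fixed $N$. Most Fourier coefficients of a lattice potential vanish, so it lies outside the generic class used there.

\smallskip\noindent
(R$_3$) We do not assume that the twist of a resonant bond is non-zero. It does vanish somewhere whenever $V$ has two local maxima of different heights. Condition \eqref{generic} only keeps its zeros away from the elliptic points.

\subsubsection*{Open problems}

(i) Prove that the non-torus set has probability at least $cN\e$ when $N\e\le1$ and $N\ge3$. This requires a set of positive measure without tori at a resonance of three rotors, about which our method says nothing.

\smallskip\noindent
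(ii) Remove the loss $\delta$.

\smallskip\noindent
(iii) Extend the results to the coupled maps and quartic oscillators simulated in \cite{MAPS}.

\section{Prerequisites}

We quote two standard results. The first is the Lov\'asz local lemma \cite[Lemma 5.1.1]{AS}. For the second see, e.g., \cite{Py,Ru}.

\begin{lemma}\label{lll}
Consider $N$ events of probability at most $t$. Suppose that each is independent of the family of all the others, with at most $n\ge1$ exceptions, and that $4tn\le1$. Then none of them occurs with probability at least $(1-2t)^N$.
\end{lemma}

\begin{lemma}\label{sublevel}
If a real function $F$ satisfies $|F^{(j)}|\ge r$ on an interval, where $j\ge1$, then the set $\{|F|\le t\}$ has measure at most $C_j(t/r)^{1/j}$.
\end{lemma}

\subsection{Local norms}

Fix $0<s<1$. A \emph{domain} is a quadruple $D=(\xi,\rho,\sigma,\kappa)$ with centre $\xi\in\R^\Lambda$, radii $\rho\in(0,\infty)^\Lambda$, and $0<\sigma\le\min\{1,\kappa\}$. We also write $D$ for the complex set
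\[
\{(I,\theta):\ |I_y-\xi_y|<\rho_y,\ |\im\theta_y|<\sigma\text{ for all }y\},
\]
and put $tD=(\xi,t\rho,t\sigma,t\kappa)$. For $f=\sum f_{k\alpha}(I-\xi)^\alpha e^{ik\cdot\theta}$ and $x\in\Lambda$, define $|f|_x=|f|_{x,D}$ by
\[
|f|_{x}^s=\sum_{k,\alpha}\Big(|f_{k\alpha}|\,\rho^\alpha\,e^{\sigma|k|+\kappa\diam(\{x\}\cup\supp k\cup\supp\alpha)}\Big)^s .
\]
\emph{Series may depend on a parameter. In that case $|f_{k\alpha}|$ means the supremum over the parameter, taken separately for each coefficient.}

The quantity $|f|_x^s$ is subadditive and defines a complete metric. The sum of the weighted coefficients is at most $|f|_x$, and hence $\sup_D|f|\le|f|_x$. If sets $S_i$ all meet a set $S$, the diameter of their union with $S$ is at most $\diam S+\sum\diam S_i$. Therefore
\begin{equation}\label{product}
|g_1\cdots g_j|_x\le e^{\kappa\diam S}\prod_i|g_i|_{y_i}\qquad\text{if }x,y_1,\dots,y_j\in S .
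\end{equation}

Let $0<\beta\le1/2$ and $D'=(1-\beta)D$. The letter $\sL$ denotes quantities of the form $C(\beta\sigma)^{-C}$, which may change from line to line. A hypothesis such as $\sL\eta\le1$ refers to a sufficiently large such quantity. For maps defined on $D'$ we set
\[
\|\Phi-\Phi'\|=\max_y\max\big\{|\theta_y\circ\Phi-\theta_y\circ\Phi'|_{y,D'},\ \rho_y^{-1}|I_y\circ\Phi-I_y\circ\Phi'|_{y,D'}\big\}.
\]

\begin{lemma}\label{norms}
{\rm(i)} $|\partial_{\theta_y}f|_{y,D'}+\rho_y|\partial_{I_y}f|_{y,D'}\le\sL\,e^{-\beta\kappa|x-y|}|f|_{x,D}$.

\noindent{\rm(ii)} The norm $|f|_x$ does not increase when $(\xi,\rho)$ is replaced by $(\xi',\rho')$ with $|\xi'_y-\xi_y|^s+(\rho'_y)^s\le\rho_y^s$ for all $y$. Here $\xi'$ may be a parameter.

\noindent{\rm(iii)} If $\sL\|\Phi-\id\|\le1$ and $\sL\|\Phi'-\id\|\le1$, then
\[
|f\circ\Phi|_{x,D'}\le|f|_{x,D},\qquad|f\circ\Phi-f\circ\Phi'|_{x,D'}\le\sL\|\Phi-\Phi'\|\,|f|_{x,D}.
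\]
{\rm(iv)} Suppose that $|\partial_{I_y}\chi|_{y,D}\le\eta$ and $|\partial_{\theta_y}\chi|_{y,D}\le\eta\rho_y$ for all $y$, with $\sL\eta\le1$. Then the Hamiltonian flow $\Phi^t$ of $\chi$ maps $D'$ into $D$ for $t\in[0,1]$, and $\|\Phi^t-\id\|\le\eta$, with $t$ regarded as a parameter.
\end{lemma}

The proof is in the Appendix.

\subsection{Averaging}

Let $h(I)$ be real analytic on $D$, and let $\omega=\partial_Ih$. For each $x$, let $\cK_x=-\cK_x$ be a subset of $\Z^\Lambda\setminus\{0\}$, which may depend on the parameter. Let $\Pi_x$ be the projection onto the modes $k\in\cK_x$.

\begin{lemma}[Normal form]\label{nf}
Fix $n\ge1$, and assume that $\rho_x\le e^{\beta\kappa|x-y|/8n}\rho_y$ for all $x,y$. Assume that there are numbers $\gamma_x\ge\rho_x$, independent of the parameter, such that
\begin{equation}\label{nonres}
|k\cdot\omega(\xi)|\ge\gamma_x,\qquad\sum_y|k_y|\,|\omega_y-\omega_y(\xi)|_y^s\le\tfrac12\gamma_x^s\qquad(k\in\cK_x).
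\end{equation}
Let $f=\sum_xf_x$, where the $f_x$ are real analytic, $|f_x|_x\le\eta\rho_x^2$ and $\sL\eta\le1$. Then there is a composition $\Phi:D'\to D$ of $n$ real Hamiltonian time-one maps such that $(h+f)\circ\Phi=h+\sum_xf^*_x$ and
\[
|f^*_x|_{x,D'}\le\sL\eta\rho_x^2,\qquad|\Pi_xf^*_x|_{x,D'}\le(\sL\eta)^n\rho_x^2 .
\]
The map $\Phi$ moves each $I_y$ by at most $\sL\eta\rho_y$ and each $\theta_y$ by at most $\sL\eta$. The constants in $\sL$ depend only on $d,s,n$.
\end{lemma}

\begin{proof}
We make $n$ steps. In each of them the domain is shrunk twice by the factor $1-\beta/2n$. Suppose that before a step we have $|f_x|_x\le C\eta\rho_x^2$ and $|\Pi_xf_x|_x\le\eta'\rho_x^2$.

Define $\chi_x$ by dividing the $k$-th Fourier coefficient of $\Pi_xf_x$ by $ik\cdot\omega(I)$. Expand $1/(k\cdot\omega)$ in a geometric series around $1/(k\cdot\omega(\xi))$. Each factor $\omega_y-\omega_y(\xi)$ that occurs has $y\in\supp k$. So \eqref{product} and \eqref{nonres} give $|\chi_x|_x\le C\eta'\rho_x$.

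Put $\chi=\sum\chi_x$, apply Lemma \ref{norms}(i) and sum over $x$. Half of the exponential decay absorbs the ratios $\rho_x/\rho_y$, and the other half makes the sum converge. Thus $\chi$ satisfies the hypothesis of Lemma \ref{norms}(iv) with $\sL\eta'$ in place of $\eta$.

Along its flow, $\frac d{dt}h\circ\Phi^t=-\sum_x(\Pi_xf_x)\circ\Phi^t$. Hence $(h+f)\circ\Phi^1=h+\sum f^+_x$, with
\begin{equation}\label{fplus}
f^+_x=(f_x-\Pi_xf_x)+(f_x\circ\Phi^1-f_x)-\int_0^1\big((\Pi_xf_x)\circ\Phi^t-\Pi_xf_x\big)\,dt .
\end{equation}
The first term is annihilated by $\Pi_x$. By Lemma \ref{norms}(iii), the other two have norm at most $\sL\eta\eta'\rho_x^2$. So each step multiplies $\eta'$ by $\sL\eta$, and multiplies the bound on $|f_x|_x$ by at most a constant.
\end{proof}

\subsection{Action-angle variables for one bond}

Let $V$ be holomorphic near $\{|\im q|\le\sigma_0\}$, and consider on $\R\times\T$ the Hamiltonian
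\[
\sh(u,\psi)=\tfrac14u^2+V(2\psi).
\]
Remove those components of its level sets which contain a critical point. What remains is a finite union of cylinders of periodic orbits, which we call \emph{regions}. Two regions are \emph{outer}, with non-contractible orbits, and the others are \emph{inner}. Each end of a region is a centre, a separatrix, or infinity.

For a periodic orbit, let $T$ be its period and put
\[
z=\min\big\{1,\ \min\nolimits_{\rm orbit}|\nabla\sh|^2\big\}.
\]
On the removed set put $z=0$. Fix $C_0\ge1$ such that the inner regions and the set $\{z<1\}$ lie in $\{|u|\le C_0\}$.

In each region let $(J,\vartheta)$ be action-angle variables. Then $\sh=\sE(J)$ and $|\sE'|=2\pi/T$. In an inner region we let $\vartheta$ vanish at the right turning point. In an outer region we let $\vartheta$ vanish on a line $\psi=\psi_*$ with $V'(2\psi_*)=0$, and choose signs so that $\psi-\vartheta$ is periodic.

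The following facts are close to results of \cite{BC1}. We need them uniformly in the energy, and give a direct proof in the Appendix.

\begin{lemma}\label{aa}
{\rm(i)} At a separatrix end of energy $E_*$, with $v=E-E_*$, one has
\begin{equation}\label{logT}
T=T_0(v)-T_1(v)\log|v|,\qquad T_0,T_1\text{ analytic at }0,\quad T_1(0)>0 .
\end{equation}
For $\zeta\le1/2$, the set $\{z\le\zeta\}$ has area at most $C\zeta|\log\zeta|$.

\noindent{\rm(ii)} Let $(u_0,\psi_0)$ lie on a periodic orbit of action $J_0$, and let $U=\max\{1,|u_0|\}$. Then $c\le UT\le C(1+|\log z|)$, and along the orbit
\[
|u-u_0|+|\sE'(J_0)-u_0/2|\le C/U .
\]
{\rm(iii)} The map $(J,\vartheta)\mapsto(u,\psi)$ extends holomorphically to
\[
|J-J_0|\le cz,\qquad|\im\vartheta|\le c/(1+|\log z|).
\]
On this set $|\im\psi|\le\sigma_0/8$ and $|u-u_0|+|\sE'(J)-u_0/2|\le C$.
\end{lemma}

\section{Secondary nearly-integrable structure at resonant bonds}\label{sec:structure}

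We may assume that $\delta\le1/2$. Let $s\in(0,1)$, $M\ge6$ and $B\ge1$ be given. They will be fixed in \S\ref{sec:kam} in terms of $V$. Put
\[
a=\frac\delta{6M},\quad n=\Big\lceil\frac{B+1}a\Big\rceil,\quad\tau=\frac a{32n},\quad R_0=8n,\quad R=R_0+\frac1\tau,
\]
\[
\lambda=\e^a,\qquad\sigma=|\log\e|^{-3/2},\qquad\kappa=\tfrac12|\log\lambda|,\qquad K=|\log\e|^3 .
\]
We take $\e$ small in terms of $d,V,\delta,s,M,B$. In particular, powers of $|\log\e|$ are negligible compared with powers of $1/\lambda$.

\subsubsection*{Removing local double resonances}

A bond $b$ is \emph{slow} if $|p_b|\le C_0\sqrt\e$. Let $z_b$ be the value of $z$ at $(p_b/\sqrt\e,q_b/2)$; it equals $1$ unless $b$ is slow. Put
\[
\mu_b=\frac\e{\min\{1,\max\{|p_b|,\sqrt\e\}\}}\in[\e,\sqrt\e],\qquad\mu(x)=\max_{\dist(x,b)\le R}\mu_b .
\]
Let $\Lambda_x$ be the set of sites within distance $R+1$ of $x$. A point $(p,q)$ is \emph{good} if the following hold for every $x$.
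\begin{itemize}
\item[(G0)] $|p_x|\le|\log\e|$.
\item[(G1)] $|\ell\cdot p|\ge\lambda^{-4M}\mu_b$ for every bond $b$ in $\Lambda_x$ and every $\ell\in\Z^\Lambda\setminus\Z b$ with $\supp\ell\subset\Lambda_x$ and $|\ell|\le2K$.
\item[(G2)] If $b$ is a slow bond in $\Lambda_x$, then $z_b\ge\lambda^{-2M}\sqrt\e$, and $z_b|p_{b'}|\ge\lambda^{-2M}\sqrt\e$ for every other bond $b'$ in $\Lambda_x$.
\end{itemize}

\begin{lemma}\label{good}
The set of good points has $\PP_0$-probability at least $(1-2\e^{1-5\delta/6})^N$.
\end{lemma}

\begin{proof}
Condition (G0) fails at $x$ with probability less than $\e$.

Let $\ell\notin\Z b$. Given $(p_b,q_b)$, the variable $\ell\cdot p$ is Gaussian with variance at least $1/2$. The mean of $\mu_b$ is at most $C\e|\log\e|$. So each inequality in (G1) fails with probability at most $C\lambda^{-4M}\e|\log\e|$. At each site there are at most $K^C$ such inequalities.

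By Lemma \ref{aa}(i), for $\sqrt\e\le\zeta\le1$,
\[
\PP_0(b\text{ is slow},\ z_b\le\zeta)\le C\sqrt\e\,\zeta|\log\e| .
\]
Given $(p_b,q_b)$, the variable $p_{b'}$ has bounded density. Summing over dyadic values of $\zeta$, we see that (G2) fails at $x$ with probability at most $C\lambda^{-2M}\e|\log\e|^2$.

Altogether, the conditions at $x$ fail with probability at most $\lambda^{-5M}\e=\e^{1-5\delta/6}$. They involve only the sites of $\Lambda_x$, so Lemma \ref{lll} applies.
\end{proof}

Call a bond $b$ \emph{marked} if $|p_b|<|p_{b'}|$ for all bonds $b'$ adjacent to it. Let $\cP=\cP(p)$ be the set of marked bonds. They are pairwise disjoint.

\begin{lemma}\label{conseq}
At a good point the following hold.

\noindent{\rm(i)} If $b\notin\cP$, then $|p_b|\ge\lambda^{-2M}\sqrt\e$ and $\mu_b\le\lambda^{2M}\sqrt\e$. In particular, slow bonds are marked.

\noindent{\rm(ii)} Each $\Lambda_x$ contains at most one slow bond.

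\noindent{\rm(iii)} If distinct bonds $b,b'$ share the site $x$, then $\big||p_b|-|p_{b'}|\big|\ge\lambda^{-4M}\mu(x)$.
\end{lemma}

\begin{proof}
If $b\notin\cP$, some adjacent bond $b'$ has $\mu_{b'}\ge\mu_b$. Then (G1) gives $|p_b|\ge\lambda^{-4M}\mu_b$, which implies (i). A slow bond has $\mu_b\ge\sqrt\e/C_0$, so (G1) gives (ii). Since $\Z^d$ has no triangles, the vectors $b\pm b'$ are not multiples of any bond. So (G1) gives (iii).
\end{proof}

\subsubsection*{Action-angle variables for all marked bonds}

The secular Hamiltonian associated with $\cP$ is
\[
H_\cP=\sum_x\frac{p_x^2}2+\e\sum_{b\in\cP}V(q_b).
\]
For each $b=(x,y)\in\cP$, write $q_x=\phi+\psi$ and $q_y=\phi-\psi$ with $(\phi,\psi)\in\T^2$. This defines a covering of phase space of degree $2^{|\cP|}$, to which we lift the symplectic form and all functions. The momenta conjugate to $\phi$ and $\psi$ are $p_x+p_y$ and $p_b$. The pair contributes
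\[
\tfrac14(p_x+p_y)^2+\e\,\sh(p_b/\sqrt\e,\psi)
\]
to $H_\cP$.

A \emph{type} consists of a set $\cP$ and a choice of a region for each $b\in\cP$. Given a type, define
\[
(I_x,\theta_x)=(p_x+p_y,\phi),\qquad(I_y,\theta_y)=(\sqrt\e J,\vartheta)\qquad\text{for }(x,y)\in\cP,
\]
and $(I_x,\theta_x)=(p_x,q_x)$ at the remaining sites. We say that $y$ \emph{carries} the marked bond $b=(x,y)$, and put $z_y=z_b$. At all other sites put $z_y=1$.

We obtain a symplectic chart $\cA$ from $(I,\theta)$ to the covering space. In this chart
\[
H_\cP\circ\cA=h^0(I)=\sum_yh_y(I_y),
\]
where $h_y$ is $I_y^2/2$, $I_y^2/4$ or $\e\sE(I_y/\sqrt\e)$. Every lift of a good point has a type, and a vector of actions $\xi$.

\begin{theorem}\label{structure}
For each lift of a good point there are a domain $D=(\xi,\rho,\sigma,\kappa)$ and a real analytic symplectic map $\Psi$, from $\frac14D$ to the complexified covering space, with the following properties.

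\noindent{\rm(i)} $\e\le\rho_y\le\lambda^3z_y\sqrt\e$, with equality on the right if $y$ carries a slow bond. Moreover, $\rho_x\le\e^{-\tau|x-y|}\rho_y$.

\noindent{\rm(ii)} $H\circ\Psi=h^0(I)+\sum_xg_x(I)+\sum_xf_x(I,\theta)$, where
\[
|g_x|_{x,D/2}\le\lambda^{M-1}\rho_x^2,\qquad|f_x|_{x,D/4}\le\e^B .
\]
{\rm(iii)} On real points, all the maps $\Psi$ of a given type are restrictions of one injective map. Different types with the same $\cP$ give disjoint images. At every real point of the image, the set of marked bonds is $\cP$.
\end{theorem}

\begin{proof}
Denote the good point by $(p^0,q^0)$. The quantities $\mu_b$, $\mu(x)$ and $z_y$ are evaluated there.

\medskip\noindent
{\bf Step 1:} \emph{The radii.} Put
\[
\hat\rho_b=\begin{cases}\lambda^3z_b\sqrt\e&\text{if $b$ is slow},\\ \lambda^{-M}\mu_b&\text{if $b\notin\cP$},\\ \lambda^{-M}\e&\text{otherwise},\end{cases}
\qquad\qquad\rho_x=\max_b\ \e^{\tau\dist(x,b)}\hat\rho_b .
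\]
By (G2) and Lemma \ref{conseq}(i), all $\hat\rho_b$, and hence all $\rho_x$, lie in $[\lambda^{-M}\e,\lambda^3\sqrt\e]$. So only bonds within distance $1/\tau$ of $x$ matter in the maximum.

Let $y$ carry a slow bond $b$. The other bonds $b'$ within that distance are not slow, by Lemma \ref{conseq}(ii). By (G2) they satisfy $\hat\rho_{b'}\le\lambda^Mz_b\sqrt\e$. Thus $\rho_y=\hat\rho_b$, and (i) follows.

We also have
\begin{equation}\label{rhomu}
\rho_y/z_y\le\min\{\lambda^3\sqrt\e,\ \lambda^{-M}\mu(x)\}\qquad\text{if }|x-y|\le R_0 .
\end{equation}
Indeed, if a slow bond lies within distance $R$ of $x$, the first entry is the smaller one, and we use (i). Otherwise $z_y=1$, and every relevant $\hat\rho_b$ is at most $\lambda^{-M}\mu(x)$.

\medskip\noindent
{\bf Step 2:} \emph{Averaging over the unmarked bonds.} Let $\Delta_y$ be the minimum of $1$ and of the numbers $|p^0_b|$ with $y\in b\notin\cP$. Then $\Delta_y\ge\lambda^{-2M}\sqrt\e$. Let $V_1$ be a periodic primitive of $V$. For complex numbers $|w_b|\le1/\lambda$, put
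\[
\chi_w=\e\sum_{b\notin\cP}w_b\,\frac{V_1(q_b)}{p_b}.
\]
On the set where $|p_y-p^0_y|<\Delta_y/4$ and $|\im q_y|<\sigma_0/2$ for all $y$, its vector field satisfies
\[
|\dot p_y|\le\frac{C\e}{\lambda\Delta_y},\qquad|\dot q_y|\le\frac{C\e}{\lambda\Delta_y^2}\le C\lambda^{4M-1}.
\]
Hence its flow $\Phi_w^t$, $t\in[0,1]$, is holomorphic in $w$ and in the initial point on
\[
\Omega=\{|p_y-p^0_y|<\Delta_y/8,\ |\im q_y|<\sigma_0/4\text{ for all }y\}.
\]
Write $V_b=V(q_b)$ and define
\[
F_b=\e\,(V_b\circ\Phi^1_w-V_b)\quad(b\in\cP),\qquad F_b=\e\int_0^1(V_b\circ\Phi^1_w-V_b\circ\Phi^t_w)\,dt\quad(b\notin\cP).
\]
When all $w_b=1$, the derivative of $\sum p_x^2/2$ along the flow is $-\e\sum_{b\notin\cP}V_b$. So the corresponding time-one map $\Phi_0$ satisfies
\[
H\circ\Phi_0=H_\cP+\sum_bF_b .
\]

Let $b=(x,x')$. For $y\in b$, the number $\e/\Delta_y$ is either $\e$, or $\mu_{b'}$ for an unmarked bond $b'$ within distance $1$ of $x$. In both cases it is at most $\lambda^{M-1}\rho_x$. Therefore $|F_b|\le C\lambda^{2M-3}\rho_x^2$ on $\Omega$, for all $w$.

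For a set $X$ of unmarked bonds, let $F_{b,X}$ be the sum of those terms of the Taylor series of $F_b$ in $w$ which involve exactly the variables indexed by $X$. We evaluate it at $w=1$. Cauchy's estimates give
\[
|F_{b,X}|\le C\lambda^{2M-3}\rho_x^2\,(2\lambda)^{|X|}.
\]
If $w$ vanishes outside $X$, the flow decouples over the connected components of $X$. So $F_{b,X}=0$ unless $X\cup\{b\}$ is connected, and $F_{b,X}$ depends only on the sites of $X\cup\{b\}$. For given $b$, there are at most $C^{j+1}$ such sets $X$ with $|X|=j$.

By (i), (G2) and Lemma \ref{aa}(iii), the chart $\cA$ is holomorphic on $2D$ and maps it into $\Omega$. The function $F_{b,X}\circ\cA$ depends on at most $2|X|+4$ sites. These lie in a set of diameter at most $|X|+3$ that contains $x$. Estimating its Taylor--Fourier coefficients on $2D$, we find
\[
|F_{b,X}\circ\cA|_{x,D}\le(C/\sigma)^{(2|X|+4)/s}\,\lambda^{-(|X|+3)/2}\,\sup_\Omega|F_{b,X}| .
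\]
Now sum the $s$-th powers over $X$. The functions $\tilde f_x=\sum_{b=(x,\cdot)}F_b\circ\cA$ satisfy
\begin{equation}\label{first}
H\circ\Phi_0\circ\cA=h^0+\sum_x\tilde f_x,\qquad|\tilde f_x|_{x,D}\le\lambda^{2M-5}\rho_x^2\le\lambda^M\rho_x^2 .
\end{equation}

\medskip\noindent
{\bf Step 3:} \emph{High order averaging.} Let
\[
\cK_x=\{k:\ 0<|k|\le K,\ \diam(\{x\}\cup\supp k)\le R_0\},\qquad\gamma_x=\min\{\lambda\sqrt\e,\ \lambda^{-M-2}\mu(x)\}.
\]
We check \eqref{nonres} for $\omega^0=\partial_Ih^0$. By Lemma \ref{aa}(iii) and Cauchy's estimates,
\begin{equation}\label{omegavar}
|\omega^0_y-\omega^0_y(\xi)|_{y,D}\le C\rho_y/z_y .
\end{equation}
By \eqref{rhomu}, this is at most $C\lambda^2\gamma_x$ when $|x-y|\le R_0$. The second inequality in \eqref{nonres} follows, and so does $\gamma_x\ge\rho_x$.

For the first inequality, let $k\in\cK_x$. If $y$ carries $b$, Lemma \ref{aa}(ii) gives $\omega^0_y(\xi)=p^0_b/2+O(\mu_b)$. Hence
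\[
|2k\cdot\omega^0(\xi)-\ell\cdot p^0|\le CK\mu(x)\le CK\sqrt\e .
\]
Here $(\ell_{x'},\ell_y)=(k_{x'}+k_y,\,k_{x'}-k_y)$ on each marked bond $(x',y)$, and $\ell=2k$ at the other sites. The vector $\ell$ is non-zero, is supported in $\Lambda_x$, and has $|\ell|\le2K$. There are three cases.
\begin{itemize}
\item If $\ell$ is not a multiple of a bond, then $|\ell\cdot p^0|\ge\lambda^{-4M}\mu(x)$ by (G1).
\item If $\ell$ is a multiple of an unmarked bond, then $|\ell\cdot p^0|\ge\lambda^{-2M}\sqrt\e$ by Lemma \ref{conseq}(i).
\item If $\ell$ is a multiple of a marked bond, then $k$ is supported at the site which carries that bond. So $|k\cdot\omega^0(\xi)|\ge2\pi\sqrt\e/T\ge c\sqrt\e/|\log\e|$.
\end{itemize}
In each case $|k\cdot\omega^0(\xi)|\ge\gamma_x$.

Apply Lemma \ref{nf} to \eqref{first} with $\beta=1/2$ and $\eta=\lambda^M$. The hypothesis on the radii holds by (i) and the choice of $\tau$, and $\sL\le1/\lambda$. We obtain a map $\Phi$ and functions $f^*_x$. Put
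\[
\Psi=\Phi_0\circ\cA\circ\Phi,\qquad g_x=\text{the $\theta$-average of }f_x^*,\qquad f_x=f^*_x-g_x .
\]
The part $\Pi_xf^*_x$ has norm at most $\lambda^n$. The other non-zero modes gain a factor $e^{-\sigma K/4}$ or $e^{-\kappa R_0/4}=\lambda^n$ when we pass from $D/2$ to $D/4$. Since $\lambda^n\le\e^{B+1}$, this proves (ii).

\medskip\noindent
{\bf Step 4:} \emph{Gluing.} The function $h^0$, the functions $\tilde f_x$ and the sets $\cK_x$ depend only on the type. The good point enters only through the domains, whose real parts are products of a box with $\T^\Lambda$.

Suppose that, at some step of Lemma \ref{nf}, the perturbations belonging to different good points agree on the overlaps of their real domains. Then so do the generating functions $\chi$. These therefore define a single vector field on the union of the domains. By uniqueness of solutions, the flows agree on the overlaps of the smaller domains, and they define an injective map. By \eqref{fplus}, the new perturbations agree as well. By induction, all the maps $\Phi$ of one type are restrictions of one injective map.

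Charts $\cA$ of different types with the same $\cP$ have disjoint images. The map $\Phi_0$ is the time-one map of a vector field that depends only on $\cP$. This proves the first two claims of (iii).

Finally, let $(p,q)$ be a real point of the image, and let $|x-y|\le1$. The map $\Phi$ takes values in $D$. So Lemma \ref{aa}(ii),(iii) and \eqref{rhomu} show that $p_y\circ\cA\circ\Phi$ is within $C\lambda^{-M}\mu(x)$ of $p^0_y$. The map $\Phi_0$ moves $p_y$ by at most $C\e/\Delta_y\le C\mu(x)$. By Lemma \ref{conseq}(iii), these displacements cannot reverse the order of $|p_b|$ and $|p_{b'}|$ for bonds meeting at $x$. Hence $\cP(p)=\cP$.
\end{proof}

\section{Twist at resonant bonds}\label{sec:twist}

We first treat a single bond. The argument, in which the singularity at the separatrix prevents the twist from vanishing identically, is taken from \cite[\S4]{BC2}.

\begin{proposition}\label{twist1}
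There are $m\ge1$ and $c_0>0$, depending only on $V$, such that each periodic orbit of $\sh$ satisfies one of the following:
\begin{itemize}
\item[\rm(a)] $|\sE''|\ge c_0$;
\item[\rm(b)] the orbit is inner, $z\ge c_0$, and $|\sE^{(j+1)}|\ge c_0$ for some $2\le j\le m$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\langle\cdot\rangle$ denote the mean over $\psi$. In an outer region $|J|=2\langle(E-V)^{1/2}\rangle$, so Jensen's inequality gives
\[
\sE''=\frac{\langle(E-V)^{-3/2}\rangle}{2\langle(E-V)^{-1/2}\rangle^3}\ge\frac12 .
\]
In an inner region we use $\sE''=-4\pi^2T'(E)/T^3$. At a separatrix end, \eqref{logT} shows that $|\sE''|$ is of order $|v|^{-1}|\log|v||^{-3}$, which tends to infinity. At a centre, $\sE''$ tends to the first Birkhoff coefficient. This is a non-zero multiple of $3V''V''''-5(V''')^2$, so it does not vanish, by \eqref{generic}.

Thus the analytic function $\sE''$ is bounded away from zero near both ends of the region. It therefore has finitely many zeros, each of finite order. The claim follows by compactness.
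\end{proof}

The same non-degeneracy holds for the whole lattice, in a diagonally dominant form.

\begin{theorem}\label{twist}
Let $M\ge3m+6$. In the setting of Theorem \ref{structure}, put $h=h^0+\sum g_x$ and $\omega=\partial_Ih$. Then $|\omega_y-\omega_y(\xi)|_{y,D/4}\le1$ for every $y$. Moreover, for every $y$ there is $j\in\{1,\dots,m\}$ such that
\begin{equation}\label{dominant}
|\partial_{I_y}^j\omega_y|-\sum_{y'\ne y}|\partial_{I_y}^j\omega_{y'}|\ge c\qquad\text{for all real $I$ with }|I-\xi|_\infty\le2\e^2 .
\end{equation}
\end{theorem}

\begin{proof}
Let $g=\sum g_x$. Apply Lemma \ref{norms}(i) and sum over $x$. The exponential decay dominates the ratios of the radii, because $\tau\le a/64$. We get
\[
|\partial_{I_y}g|_{y,2D/5}\le\sL\lambda^{M-1}\rho_y .
\]
Together with \eqref{omegavar}, this gives the first claim.

Next apply Lemma \ref{norms}(i) to $\partial_{I_y}g$: first $j-1$ times in $I_y$, passing to $D/3$, and then once in $I_{y'}$. Summing over $y'$, we obtain on $D/4$
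\begin{equation}\label{correction}
\sum_{y'}|\partial_{I_y}^j\partial_{I_{y'}}g|\le\lambda^{M-2}\rho_y^{1-j}\qquad(1\le j\le m).
\end{equation}
The Hessian of $h^0$ is diagonal. So it remains to compare \eqref{correction} with $h_y^{(j+1)}$.

If $y$ carries no bond, then $h_y''\ge1/2$, and we take $j=1$. Suppose that $y$ carries a bond. Then
\[
h_y^{(j+1)}=\e^{(1-j)/2}\,\sE^{(j+1)} .
\]
In the range considered, $J$ varies by at most $2\e^{3/2}$. Also $|\sE^{(j+2)}|\le Cz_y^{-j-1}$, by Lemma \ref{aa}(iii). In case (a) of Proposition \ref{twist1} take $j=1$. Since $z_y\ge\sqrt\e$, we have $|h''_y|\ge c_0/2$ throughout the range, and \eqref{correction} is negligible.

In case (b), take the $j$ given there. Then $|h_y^{(j+1)}|\ge\frac12c_0\e^{(1-j)/2}$ throughout the range. The bond is slow, so $\rho_y\ge c_0\lambda^3\sqrt\e$. Hence the right side of \eqref{correction} is at most $C\lambda^{M-3m+1}\e^{(1-j)/2}$, which is again negligible.
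\end{proof}

\section{Maximal KAM tori and proof of the main results}\label{sec:kam}

Put
\[
\nu=3m+4,\qquad A=(m+2)\nu+3,\qquad s=\frac1{\nu A+1}.
\]
We need the following form of Arnold's iteration \cite{A}.

\begin{theorem}\label{kam}
There are $r_*,C>0$, depending only on $d$ and $m$, such that the following holds for $r\le r_*$. Let $Q\subset\R^\Lambda$ be the closed cube with centre $\xi$ and half-side $r$. Let $D=(\xi,2r,\sigma,\kappa)$ be a domain with all radii equal to $2r$ and with $\sigma\ge|\log r|^{-2}$. Let $h(I)$ and $f_x$ be real analytic on $D$, and put $\omega=\partial_Ih$. Assume that:
\begin{itemize}
\item[\rm(K1)] $|\omega_y-\omega_y(\xi)|_y\le1$ for all $y$;
\item[\rm(K2)] for each $y$ there is $1\le j\le m$ such that the left side of \eqref{dominant} is at least $r$ on $Q$;
\item[\rm(K3)] $|f_x|_x\le r^A$ for all $x$.
\end{itemize}
Then $Q\times\T^\Lambda$ contains a compact union of maximal KAM tori of $h+\sum f_x$ whose relative volume is at least $(1-Cr)^N$.
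\end{theorem}

\begin{proof}
In this proof put $\beta=|\log r|^{-1}$, $K=|\log r|^5$ and $\gamma=r^{3m+1}$. Then $\sL\le|\log r|^C$. Cut $Q$ into equal cubes of half-side $\tilde r\in[r^\nu/2,r^\nu]$. We regard the centre $\xi'$ of such a cube as a parameter, and give it the uniform distribution. Its coordinates are then independent.

\medskip\noindent
{\bf Step 1:} \emph{Averaging on all small cubes at once.} By Lemma \ref{norms}(ii), the bounds in (K1) and (K3) persist on the domain with centre $\xi'$ and radii $cr$. So, on $\tilde D=(\xi',4\tilde r,\sigma,\kappa)$,
\begin{equation}\label{var}
|\omega_y-\omega_y(\xi')|_y\le Cr^{\nu-1}=Cr^2\gamma .
\end{equation}
Call $k$ \emph{$x$-short} if $0<|k|\le K$ and $\supp k$ lies within distance $K$ of $x$. Let $\cK_x$ be the set of $x$-short $k$ with $|k\cdot\omega(\xi')|\ge\gamma$.

Lemma \ref{nf} applies with $n=\nu A+1$, $\gamma_x=\gamma$ and $\eta=r^A/(4\tilde r)^2$. Note that $\sL\eta\le r^{\nu+2}$. It gives maps $\Phi$ and functions $f_x^*$, depending on $\xi'$, such that on $(1-\beta)\tilde D$
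\[
|f^*_x|_x\le r^{A-1},\qquad|\Pi_xf^*_x|_x\le r^{\nu A+1}.
\]
Let $a_{x,k}$ be the contribution of the mode $k$ to $|f^*_x|^s_x$. By our convention on parameters, \emph{the numbers $a_{x,k}$ do not depend on $\xi'$}, and $\sum_ka_{x,k}\le1$.

\medskip\noindent
{\bf Step 2:} \emph{Selecting the cubes.} Let $0<|k|\le1/r$, and choose $y$ with $|k_y|=|k|_\infty$. By (K2), $|\partial^j_{I_y}(k\cdot\omega)|\ge r$ on $Q$. By (K1), $k\cdot\omega$ varies by less than $\gamma$ when $I_y$ varies by $\tilde r$. Fix the coordinates other than $I_y$ in any way. Lemma \ref{sublevel} then shows that
\begin{equation}\label{prob}
|k\cdot\omega|<2\gamma\quad\text{for a proportion at most }C(\gamma/r)^{1/m}/r=Cr^2\text{ of the values }I_y=\xi'_y .
\end{equation}

Let $\xi'_{[x]}$ be the point that agrees with $\xi'$ within distance $2K$ of $x$, and with $\xi$ elsewhere. If $|x-y|\le K$, then (K1) gives $|\omega_y(\xi')-\omega_y(\xi'_{[x]})|\le2e^{-\kappa K}$. So every $x$-short $k\notin\cK_x$ satisfies $|k\cdot\omega(\xi'_{[x]})|<2\gamma$. Put
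\[
Z_x=\sum_{k\ x\text{-short}}a_{x,k}\,\mathbf 1\big\{|k\cdot\omega(\xi'_{[x]})|<2\gamma\big\}.
\]
By \eqref{prob}, the mean of $Z_x$ is at most $Cr^2$. So $Z_x>r$ with probability at most $Cr$. This event depends only on the coordinates within distance $2K$ of $x$. We keep the cubes with $Z_x\le r$ for all $x$. By Lemma \ref{lll}, their proportion is at least $(1-Cr)^N$.

If $3^N\le r^{-1/2}$, we also discard the cubes with $|k\cdot\omega(\xi')|<2\gamma$ for some $0<|k|_\infty\le r^{-1/(2N)}$. There are at most $1/r$ such $k$, and each has $|k|\le1/r$. By \eqref{prob}, this removes a proportion at most $Cr$. Since now $Nr\le r^{1/2}$, the remaining proportion is still at least $(1-Cr)^N$, with a larger $C$.

\medskip\noindent
{\bf Step 3:} \emph{The new data.} Fix a cube that has been kept. Let $Q^+$ be the concentric cube of half-side $r^+=(1-r)\tilde r$, and put
\[
D^+=\big(\xi',2r^+,(1-\beta)^2\sigma,(1-\beta)^2\kappa\big).
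\]
Let $g_x$ be the $\theta$-average of $f_x^*$. Put $h^+=h+\sum g_x$ and $f^+_x=f^*_x-g_x$.

On $D^+$, the function $f^+_x$ consists of three parts.
\begin{itemize}
\item The modes in $\cK_x$ have norm at most $r^{\nu A+1}$.
\item The other $x$-short modes have norm at most $Z_x^{1/s}\le r^{\nu A+1}$.
\item The remaining modes have norm at most $e^{-\beta\sigma K/2}\le e^{-|\log r|^2/2}$.
\end{itemize}
Hence $|f^+_x|_x\le(r^+)^A$, which is (K3) for the new data.

Let $g=\sum g_x$. As in \eqref{correction}, Lemma \ref{norms}(i) bounds $|\partial_{I_y}g|_y$, and the sums $\sum_{y'}|\partial^j_{I_y}\partial_{I_{y'}}g|$ with $j\le m$, by
\[
\sL\,r^{A-1}\tilde r^{-m-1}\le r^{\nu}.
\]
So (K2) holds with $r^+$ in place of $r$. Also \eqref{var} remains true for the new frequencies, and this gives (K1). Finally, $(1-\beta)^2\sigma\ge|\log r^+|^{-2}$.

The map $\Phi$ moves each action by less than $r\tilde r$, and each angle by at most $r^{\nu+2}$. So it sends $Q^+\times\T^\Lambda$ into the interior of the small cube times $\T^\Lambda$. By Cauchy's estimates on polydiscs, $\|d\Phi-\id\|\le r$ on $D^+$, in the operator norm of $\ell^\infty$.

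\medskip\noindent
{\bf Step 4:} \emph{The limit.} Iterate the construction. At stage $j$ we have finitely many cubes $Q_j$ of half-side $r_j$, with $r_j^\nu/4\le r_{j+1}\le r_j^\nu$. Each comes with a centre $\xi_j$, a Hamiltonian $h_j+f_j$, and a composed symplectic map $\Psi_j$ with $\|d\Psi_j-\id\|\le1/2$. The analyticity widths stay above $\sigma/2$.

The sets $\Psi_j(Q_j\times\T^\Lambda)$ of one stage are disjoint, and each lies in a set of the previous stage. The intersection over $j$ of their unions is compact. Its relative volume is at least $\prod_j(1-Cr_j)^N\ge(1-C'r)^N$.

Consider a nested sequence of these sets. The maps $W_j=\Psi_j(\xi_j,\cdot)$ satisfy $|W_{j+1}-W_j|_\infty\le Cr_j$ for $|\im\theta|_\infty<\sigma/2$. They converge to an analytic Lagrangian embedding $W$, whose image is the intersection of the sequence.

By \eqref{var} and Step 3, the frequencies $\omega^{(j)}=\partial_Ih_j(\xi_{j+1})$ converge to a vector $\omega^\infty$, and $|\omega^\infty-\omega^{(j)}|_\infty\le Cr_j^2\gamma_j$, where $\gamma_j=r_j^{3m+1}$. The vector field of $f_j$ tends to zero. So $W$ carries the linear flow of frequency $\omega^\infty$ to the flow of $h+\sum f_x$.

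By the end of Step 2, for all large $j$ we have $|k\cdot\omega^\infty|\ge\gamma_j$ whenever $0<|k|_\infty\le r_j^{-1/(2N)}$. Since $r_{j+1}\ge r_j^\nu/4$, the vector $\omega^\infty$ is Diophantine.
\end{proof}

\subsection*{Proof of Theorem \ref{main}}

Take $s$ as above, $M=3m+6$, $B=2A$ and $r=\e^2$. For each type, tile the action space by cubes of half-side $r$. Consider the cubes $Q$ that contain the actions $\xi$ of a lifted good point of that type. By (G0) there are finitely many.

For each such cube choose one such point, and let $\Psi$ be the map of Theorem \ref{structure}. Since $\rho_y\ge\e$, Lemma \ref{norms}(ii) allows us to move the centre to that of $Q$ and take all radii equal to $2r$. By Theorems \ref{structure} and \ref{twist}, the Hamiltonian $H\circ\Psi$ then satisfies (K1)--(K3). So Theorem \ref{kam} gives a compact union of tori $\cT_Q\subset Q\times\T^\Lambda$, of relative volume at least $e^{-N\e}$.

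On $Q\times\T^\Lambda$ we have $|H\circ\Psi-h^0|\le CN\e$. By (G0) and Lemma \ref{aa}, $h^0$ oscillates on $Q$ by at most $CNr|\log\e|\le N\e$. Since $\Psi$ preserves volume,
\[
\int_{\Psi(\cT_Q)}e^{-H}\ge e^{-CN\e}\int_{Q\times\T^\Lambda}e^{-h^0}=e^{-CN\e}\int_{\cA(Q\times\T^\Lambda)}e^{-H_\cP}.
\]

Fix $\cP$, and sum over its types and cubes. By Theorem \ref{structure}(iii), the sets $\Psi(\cT_Q)$ overlap only in null sets. The sets $\cA(Q\times\T^\Lambda)$ cover all $2^{|\cP|}$ lifts of each good point whose set of marked bonds is $\cP$. Let $\cT_\cP$ be the projection of $\bigcup\Psi(\cT_Q)$ to the original phase space. The projection is at most $2^{|\cP|}$ to one, so
\[
\int_{\cT_\cP}e^{-H}\ge e^{-CN\e}\int_{\{\text{good},\ \cP(p)=\cP\}}e^{-H_\cP}.
\]
By Theorem \ref{structure}(iii), the sets $\cT_\cP$ are pairwise disjoint. Let $\cT$ be their union. Since $|H_\cP-\sum p_x^2/2|\le CN\e$, we obtain from \eqref{density} and Lemma \ref{good}
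\[
\PP(\cT)\ge e^{-CN\e}\,\PP_0(\text{good})\ge e^{-CN\e}(1-2\e^{1-5\delta/6})^N\ge\exp(-N\e^{1-\delta}).
\]

It remains to check that the tori project to tori. A deck transformation commutes with the flow, and the flow is minimal on each torus. So a deck transformation either moves a torus off itself, or acts on it as a translation. The projection is thus an embedded quotient of the torus by a finite group of translations. This is again a maximal KAM torus. \qed

\subsection*{Proof of Theorem \ref{primary}}

We use the conjugate point criterion of converse KAM theory (compare \cite{MMS}). Let an orbit lie on an invariant Lagrangian $C^1$ graph. The tangent spaces along the orbit are graphs of symmetric matrices $S(t)$. These satisfy $\dot S+S^2+\partial_q^2H=0$. Hence, for every $\zeta:[0,T]\to\R^\Lambda$ vanishing at both ends,
\begin{equation}\label{index}
\int_0^T\big(|\dot\zeta|^2-\partial^2_qH\,\zeta\cdot\zeta\big)\,dt=\int_0^T|\dot\zeta-S\zeta|^2\,dt\ge0 .
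\end{equation}

Let $q_*$ be a minimum point of $V$. Put $v=V''(q_*)$ and $T=2\pi/\sqrt{v\e}$. For a small constant $c_1$ and a bond $b$, let $\mathcal E_b$ be the event
\[
|q_b-q_*|\le c_1,\qquad|p_b|\le c_1\sqrt\e,\qquad|p_{b'}|\ge1\ \text{ for all $b'$ adjacent to }b .
\]
Consider an orbit starting in $\mathcal E_b$. We always have $|\dot p_y|\le C\e$, so $|p_{b'}|\ge1/2$ on $[0,T]$ for the adjacent bonds. Integration by parts then shows that the time integrals of $V'(q_{b'})$ and $V''(q_{b'})$ over subintervals of $[0,T]$ are bounded by $C$. In particular,
\[
p_b(t)=p_b(0)-2\e\int_0^tV'(q_b)\,dt'+O(\e).
\]
Gronwall's inequality, in the time $\sqrt\e\,t$, gives $|q_b-q_*|\le C(c_1+\sqrt\e)$ on $[0,T]$. So $V''(q_b)\ge v/2$ there, if $c_1$ and $\e$ are small.

Take $x\in b$ and $\zeta=\sin(\pi t/T)\mathbf 1_x$. The left side of \eqref{index} is at most
\[
\frac{\pi^2}{2T}-\frac{\e vT}4+C\e=-\frac\pi4\sqrt{v\e}+C\e<0 .
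\]
Hence no invariant Lagrangian $C^1$ graph meets $\mathcal E_b$.

Now $\PP_0(\mathcal E_b)\ge c\sqrt\e$. There are at least $cN$ bonds at mutual distance at least $4$, and the corresponding events are $\PP_0$-independent. By \eqref{density}, the probability that none of them occurs is at most
\[
e^{CN\e}(1-c\sqrt\e)^{cN}\le e^{-c'N\sqrt\e}.
\]
This proves the theorem. \qed

\appendix
\section{Proofs of elementary lemmata}

\subsection*{Proof of Lemma \ref{norms}}

Write a monomial as a product of factors $I_y-\xi_y$ and $e^{\pm i\theta_y}$. Their norms $|\cdot|_y$ are $\rho_y$ and $e^\sigma$. Let $S=\{x\}\cup\supp k\cup\supp\alpha$.

(i) Only monomials with $y\in S$ contribute. For these, $|x-y|\le\diam S$, and the diameter entering the norm $|\cdot|_y$ of the derivative is at most $\diam S$. So the loss in $\kappa$ gives the factor $e^{-\beta\kappa|x-y|}$. The losses in $\sigma$ and $\rho$ absorb the factors $|k_y|$ and $\alpha_y$.

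(ii) In the new domain, $|I_y-\xi_y|_y^s\le|\xi'_y-\xi_y|^s+(\rho_y')^s$. Apply \eqref{product}.

(iii) Let $t=\|\Phi-\id\|$, and suppose that $t^s\le s\beta\sigma/4$. On $D'$,
\begin{align*}
|(I_y-\xi_y)\circ\Phi|_y^s&\le\big((1-\beta)^s+t^s\big)\rho_y^s\le(1-\beta/2)^s\rho_y^s,\\
|e^{\pm i\theta_y}\circ\Phi|_y^s&\le e^{s(1-\beta)\sigma}(1-t^s)^{-1}\le e^{s(1-\beta/2)\sigma}.
\end{align*}
So \eqref{product} gives the first bound. For the second, replace $\Phi$ by $\Phi'$ in one factor at a time. This multiplies the estimate for the $s$-th power of the norm by $C(|k|+|\alpha|)\|\Phi-\Phi'\|^s$. The unused gain $(1-\beta/2)^{s|\alpha|}e^{-s\beta\sigma|k|/2}$ absorbs $|k|+|\alpha|$, at the cost of a factor $\sL$.

(iv) Work with series whose coefficients are continuous in $t\in[0,1]$. Integration from $0$ to $t$ does not increase their norms. Let $X_\chi$ be the Hamiltonian vector field. By (iii), the map $\Phi^t\mapsto\id+\int_0^tX_\chi\circ\Phi^{t'}dt'$ is a contraction of the ball $\|\Phi^t-\id\|\le\eta$. \qed

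\subsection*{Proof of Lemma \ref{aa}}

(i) Near a saddle choose analytic coordinates in which $\sh-E_*=\mathsf x\mathsf y$. The area form is $w\,d\mathsf x\wedge d\mathsf y$, with $w=\sum w_{ij}\mathsf x^i\mathsf y^j$ and $w_{00}>0$. The time needed to cross a small square is the integral of $w(\mathsf x,v/\mathsf x)\,d\mathsf x/\mathsf x$. Integrating term by term, we get an analytic function of $v$ minus $(\sum_jw_{jj}v^j)\log|v|$. The time spent away from the saddles is analytic in $v$. Summing over the passages gives \eqref{logT}.

At a separatrix end or a centre, $z$ is comparable to the distance in energy from that end. At a centre, $T$ has a finite positive limit. The bound on the area $\int T\,dE$ follows.

(ii) The bounds on $UT$ follow from (i) for bounded energy, and are clear for large energy. Along the orbit $|u^2-u_0^2|\le C$, so $|u-u_0|\le C/U$. In inner regions, $U$ and $\sE'$ are bounded. In outer regions, $u/2=\dot\psi=\sE'\partial_\vartheta\psi$, so
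\begin{equation}\label{mean}
\sE'(J)=\frac1{2\pi}\int_0^{2\pi}\frac u2\,d\vartheta .
\end{equation}
This proves (ii).

(iii) Let $X$ be the Hamiltonian vector field of $\sh$, and let $Y=\nabla\sh/(\nabla\sh\cdot\nabla\sh)$. At a point of the orbit put $g=|\nabla\sh|$ and $\bar g=\min\{1,g\}$. Then $\bar g/g\ge c/U$ and $g\bar g\ge czU$.

For a small constant $c_1\le\sigma_0/8$, consider the complex ball of radius $c_1\bar g$ around that point. On this ball $X$ and $Y$ are holomorphic, with $|X|\le Cg$ and $|Y|\le C/g$. So, starting in the ball of half the radius, their flows stay in the full ball for complex times up to $c\bar g/g$ and $cg\bar g$, respectively. On a smaller ball their derivatives are bounded, by Cauchy's estimates.

Let $o$ be the point of the orbit where $\vartheta=0$. It follows that
\[
\Gamma(t,v)=\Phi_Y^{Uv}\big(\Phi_X^{t/U}(o)\big)
\]
is holomorphic for $|\im t|\le c_2$ and $|v|\le c_2z$, and stays within $c_1$ of the orbit. It is periodic in $t$, with period $S=UT$, and $\sh\circ\Gamma=\sh(o)+Uv$. Moreover,
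\[
\Gamma^*(du\wedge d\psi)=w\,dv\wedge dt,\qquad|w|\le C,\qquad w(t,0)=1 .
\]
Hence $|w-1|\le C|v|/z$.

The curve on which $\vartheta=0$ is an integral curve of $Y$. So, up to a common sign,
\[
J-J_0=\frac1{2\pi}\int_0^v\!\!\int_0^Sw\,dt\,dv,\qquad\vartheta=2\pi\int_0^tw\,dt\Big/\int_0^Sw\,dt .
\]
Restrict to $|v|\le c_3z/S$, with $c_3$ small. Then
\[
J-J_0=\frac{Sv}{2\pi}\big(1+O(c_3)\big),\qquad\frac{S\vartheta}{2\pi}-t=O(c_3).
\]
By Rouch\'e's theorem, these relations can be inverted holomorphically for $|J-J_0|\le cz$ and $|\im\vartheta|\le c/S$. Since $S\le C(1+|\log z|)$, this gives the extension and the bounds on $u$ and $\psi$.

The bound on $\sE'$ follows from $\sE'=\pm2\pi U/\int_0^Sw\,dt$ in inner regions. In outer regions it follows from the analytic continuation of \eqref{mean}. \qed

\end{document}
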